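\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumP}{Assumption}
\renewcommand{\theassumP}{P.\arabic{assumP}}
\newtheorem{assumF}{Assumption}
\renewcommand{\theassumF}{F.\arabic{assumF}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\fa}{\mathfrak{a}}
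\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{An enstrophy cascade for hyperviscous and viscous\\ Navier--Stokes Equations driven by L\'evy noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary states of a two-dimensional flow in a periodic channel, forced by finitely many independent L\'evy processes, when the viscosity $\nu$ tends to zero and the force is kept fixed. We prove that the enstrophy is dissipated anomalously: its mean flux through every wavenumber between the forcing scale and Kraichnan's dissipation scale stays above a positive constant. For hyperviscosity of order $p\ge8$ this holds for noise with finite fourth moments, Brownian motion included, whose mean square wavenumber is below the second eigenvalue of the Laplacian. For the usual viscosity it holds when the lowest mode is forced by a stable process of small index. Both results apply to every invariant measure, and no hypothesis is made on the solutions.
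\end{abstract}

\section{Introduction}\label{sec-intro}

The subject of this paper is the vorticity equation
\begin{equation}\label{eqn-NSE}
\ud\omega+\bigl[u\cdot\nabla\omega+\nu(-\Delta)^p\omega\bigr]\ud t=\sum_{j=1}^J b_je_j\,\ud L_j(t),
\qquad u=(\partial_y\psi,-\partial_x\psi),\quad -\Delta\psi=\omega,
\end{equation}
in the channel $D=(\R/\ell\mathbb{Z})\times(0,\pi)$, where $\ell>0$ is arbitrary. Here $\Delta$ is the Dirichlet Laplacian, $e_j$ are its eigenfunctions, $L_j$ are independent real L\'evy processes and $p\ge1$ is an integer. For $p=1$ these are the Navier--Stokes Equations (NSEs) with stress-free walls and zero net flow. For $p>1$ they are the hyperviscous NSEs, widely used in simulations of two-dimensional turbulence, see \cite{BE}. The right-hand side does not depend on $\nu$.

We recall first what is known for Gaussian noise. On the torus and for fixed $\nu$, the invariant measure is unique under weak conditions, see Hairer and Mattingly \cite{HM} and the monograph \cite{KS}. By the It\^o formula, the mean rate of enstrophy dissipation equals the rate of injection and so is independent of $\nu$. This identity does not say at which scales the dissipation takes place. Kraichnan \cite{Kr} and Batchelor \cite{Ba} predicted that, as $\nu\to0$, the enstrophy is carried to wavenumbers of order $\nu^{-1/(2p)}$. Kuksin \cite{Ku} proved that the laws of $\sqrt\nu\,\omega$ have limit points, which are invariant under the Euler equations. In this limit the enstrophy balance is only known to survive as an inequality, see \cite[Chapter 5]{KS}. A strict inequality would mean that there is a cascade. Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW} derived the flux laws of the cascade from unproved assumptions on the solutions. Unconditional results are available for passive scalars, which obey a linear equation, see \cite{BCG,BBPS}. In the opposite direction, Constantin and Ramos \cite{CR} showed that there is no anomalous dissipation under a steady force and a fixed linear damping.

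For noise with jumps the theory is more recent. Martingale solutions are constructed by Brze\'zniak, Kosmala, Motyl and Razafimandimby \cite{BKMR}, whose paper is our starting point. They draw attention to the long-time behaviour under forces of the form used in \eqref{eqn-NSE}, and to the fact that results for one class of L\'evy processes often do not carry over to another. Invariant measures for stable noise were obtained in \cite{DXZ}, and uniqueness for degenerate subordinated Brownian motion in \cite{PZZ}. In these works the viscosity is fixed.

Our goal is to prove that the cascade exists. Theorem \ref{thm-main} does so for $p\ge8$ and an explicit open set of amplitudes $(b_j)$. No smallness is assumed, see Example \ref{ex-two}. Theorem \ref{thm-stable} does so for $p=1$, when $L_1$ is stable of index $\alpha<2/25$. We are not aware of an earlier proof of anomalous enstrophy dissipation in the stationary states of \eqref{eqn-NSE}, for any $p$ and any force independent of $\nu$.

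Let us describe the method. We do not try to control the typical flow, whose Reynolds number is of order $\nu^{-3/2}$. We show instead that, for a fraction of time which does not vanish with $\nu$, the flow is close to a large multiple of the shear $\omega=\sin y$. The distance to the shear is then small but independent of $\nu$, and it is controlled in a smooth norm only on average in time. We prove that during these periods the $x$-dependent part of the flow is in fact as small as a power of $\nu$, and that it sends the enstrophy it receives to small scales.

Several ingredients are borrowed. The difference between enstrophy and energy is used as in Marchioro \cite{Ma}, and the form $Q$ of Lemma \ref{lem-Q} is Arnold's \cite{Ar}. Positive commutators for shear flows appear in Grenier, Nguyen, Rousset and Soffer \cite{GNRS} and, for the sinusoidal profile, in Wei and Zhang \cite{WZ}; Lemma \ref{lem-Phi} is a variant of their estimates. That shear produces anomalous dissipation in Kuksin's scaling is the idea of the linear result \cite{BCG}. Nonlinear decay near sinusoidal flows was proved in \cite{LX,WZZ} for perturbations which vanish with the viscosity.

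We should say what is not proved. The case of $p=1$ and noise of finite variance remains open. Our method needs smoothness for a real reason: in weak norms a shear flow can be approximated by steady flows which are not shears, see \cite{LZ,CEW}. The numbers $8$ and $2/25$ are not optimised. We obtain neither the value of the flux in Theorem \ref{thm-main} nor the energy spectrum.

The paper is organised as follows. Section \ref{sec-prelim} contains the functional setting and Section \ref{sec-statement} the assumptions and results. In Section \ref{sec-apriori} we show that the flow visits a neighbourhood of the shear. Section \ref{sec-forms} introduces two quadratic forms, which are used in Section \ref{sec-window} to prove the main estimate. Theorems \ref{thm-main} and \ref{thm-stable} are proved in Sections \ref{sec-proof} and \ref{sec-stable}. The standard moment bounds are derived in Appendix \ref{app}.

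\subsection*{Notation.}
Unless stated otherwise, $c$ and $C$ denote positive constants which depend only on $\ell$, $p$, the numbers $b_j$ and the laws of the processes $L_j$. They never depend on $\nu$ or on the invariant measure. We always assume $\nu\le1$. The symbol $\mathbb{D}$ stands for spaces of c\`adl\`ag functions, and $[\zeta]$ for the quadratic variation of $\zeta$.

\section{Preliminaries}\label{sec-prelim}

\subsection{Spaces and operators}

Let $H=L^2(D)$, with the inner product $\ip fg=\frac{2}{\pi\ell}\int_Dfg$ and the norm $|\cdot|$. Let $A=-\Delta$. We use the orthonormal basis of eigenfunctions
\[
\sin ny,\qquad \sqrt2\cos kx\,\sin ny,\qquad \sqrt2\sin kx\,\sin ny,\qquad n\ge1,\quad k\in\tfrac{2\pi}{\ell}\{1,2,\dots\},
\]
listed as $e_1,e_2,\dots$ in the order of increasing eigenvalues $\lambda_j$. Thus $e_1=\sin y$ and $\lambda_1=1<\lambda_2$. We put $\beta=1-1/\lambda_2$ and $w_j=\ip w{e_j}$.

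The space $H^s$ has the norm $|f|_s=|A^{s/2}f|$. Extending functions oddly in $y$, we identify it with a subspace of a periodic Sobolev space, so that the usual product and interpolation inequalities apply. By $P_N$ we denote the projection onto the modes with $\lambda_j\le N^2$. The Hardy inequality and its dual read
\begin{equation}\label{eqn-Hardy}
|f/\sin y|\le C|f|_1,\qquad |f|_{-1}\le C|f\sin y| .
\end{equation}

A function is called \emph{zonal} if it depends only on $y$, and \emph{non-zonal} if its mean in $x$ vanishes. We write $f=f^0+f^{\ne}$ for the corresponding decomposition. For $w\in H$ we put
\[
W=w^0,\qquad v=w^{\ne},\qquad a=w_1,\qquad w^\circ=w-ae_1,\qquad \cE(w)=|w|^2-|w|_{-1}^2 .
\]
Note that $\cE$ does not depend on $a$, and that $\beta|w^\circ|^2\le\cE(w)\le|w^\circ|^2$.

\subsection{The non-linear map}

Let $u_f=(\partial_y,-\partial_x)A^{-1}f$ and $B(f,g)=u_f\cdot\nabla g$. Then
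\begin{equation}\label{eqn-B}
\ip{B(f,g)}{g}=\ip{B(f,g)}{A^{-1}f}=0,\qquad |u_f|_{L^\infty}\le C|f|_1,\qquad |B(f,g)|\le C|f|_1|g|_1 .
\end{equation}
For a zonal $W$ and a non-zonal $v$ we put
\[
\cL_Wv=U_W\,\partial_xv-W'\,\partial_xA^{-1}v,\qquad U_W=\partial_yA^{-1}W .
\]
This operator depends linearly on $W$, and
\begin{equation}\label{eqn-split}
B(w,w)^0=B(v,v)^0,\qquad B(w,w)^{\ne}=\cL_Wv+B(v,v)^{\ne},\qquad |\ip{B(v,v)}{e_1}|\le C|v|^2 .
\end{equation}
With $\Lambda=I-A^{-1}$ we have $\cL_{e_1}v=\cos y\,\partial_x\Lambda v$. On non-zonal functions, $\beta\le\Lambda\le1$.

\section{Statement of the problem}\label{sec-statement}

\subsection{Assumptions}

The processes $L_1,\dots,L_J$ are independent and satisfy one of the following two assumptions.

\begin{assumP}\label{P1}
For every $j$, $\E L_j(1)=0$, $\E L_j(1)^2=1$ and $\E L_j(1)^4<\infty$.
\end{assumP}

\begin{assumP}\label{P2}
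The processes $L_j$, $j\ge2$, are as in Assumption \ref{P1}. The process $L_1$ is a non-zero symmetric $\alpha$-stable process with $0<\alpha<2/25$, and $b_1\neq0$.
\end{assumP}

The next two assumptions concern the amplitudes. We write $\sum^{\ne}$ for a sum over the non-zonal modes $e_j$.

\begin{assumF}\label{F1}
$q_0:=\sum^{\ne}b_j^2(1-1/\lambda_j)>0$, i.e.\ at least one non-zonal mode is forced.
\end{assumF}

\begin{assumF}\label{F2}
$\sum_jb_j^2<\lambda_2\sum_jb_j^2/\lambda_j$.
\end{assumF}

Assumption \ref{F2} says that the ratio of enstrophy input to energy input is less than $\lambda_2$, so that the flow is forced at the largest scales. It implies $b_1\ne0$. Assumption \ref{F1} cannot be dropped, since a zonal force preserves the zonal flows and on them the equation is linear.

\begin{example}\label{ex-two}
Let $\ell>2\pi/\sqrt3$, so that $\lambda_2=1+(2\pi/\ell)^2$. The force
\[
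b_1\sin y\,\ud L_1+b_2\sqrt2\cos(2\pi x/\ell)\sin y\,\ud L_2
\]
satisfies Assumptions \ref{F1} and \ref{F2} for all $b_1,b_2\ne0$, however small $b_1/b_2$ is.
\end{example}

\subsection{Definitions and the main results}

The noise is c\`adl\`ag and takes values in a finite-dimensional space of smooth functions. Subtracting it reduces \eqref{eqn-NSE} to a deterministic problem covered by the classical theory. Hence for each initial datum in $H$ there is a unique solution with paths in $\mathbb{D}([0,T];H)\cap L^2(0,T;H^p)$ for all $T$, and the solutions form a Feller Markov process. Invariant measures exist by Lemma \ref{lem-moments}. For each $\nu$, let $\mu_\nu$ be any one of them.

\begin{definition}
The \emph{enstrophy flux} through a wavenumber $K\ge\sqrt{\lambda_J}$ is
\[
\Pi_\nu(K)=\nu\int_H|(I-P_K)\omega|_p^2\,\mu_\nu(\ud\omega).
\]
\end{definition}

The modes above $K$ are not forced, so whatever they dissipate has been brought to them by the non-linear term. Indeed, under Assumption \ref{P1} the It\^o formula gives
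\begin{equation}\label{eqn-balance}
\nu\int|\omega|_p^2\,\ud\mu_\nu=\eta:=\frac12\sum_jb_j^2,\qquad \Pi_\nu(K)=\int\ip{B(\omega,\omega)}{P_K\omega}\,\ud\mu_\nu .
\end{equation}

\begin{theorem}\label{thm-main}
Let $p\ge8$ and let Assumptions \ref{P1}, \ref{F1} and \ref{F2} hold. There exist $c_*,\nu_0>0$ such that for every $\nu\le\nu_0$ and every invariant measure $\mu_\nu$,
\[
\Pi_\nu(K)\ge c_*\qquad\text{for all }\ \sqrt{\lambda_J}\le K\le\nu^{-1/(2p)} .
\]
\end{theorem}

\begin{corollary}\label{cor-limit}
Under the same assumptions, the laws of $\sqrt\nu\,\omega$ under $\mu_\nu$ are tight on $H$. Every limit point $\mu_0$ as $\nu\to0$ satisfies
\[
\int|w|_p^2\,\mu_0(\ud w)\le\eta-c_* ,
\]
so the enstrophy balance \eqref{eqn-balance} is lost in the inviscid limit. Moreover, $\mu_0$ gives positive mass to the set of non-zero zonal flows.
\end{corollary}

\begin{theorem}\label{thm-stable}
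Let $p=1$ and let Assumptions \ref{P2} and \ref{F1} hold. For any choice of the invariant measures $\mu_\nu$,
\[
\liminf_{\nu\to0}\Pi_\nu(\nu^{-1/2})\ge q_0/2 .
\]
\end{theorem}

The number $q_0/2$ is the whole rate at which the non-zonal forces inject $\cE/2$.

\section{A priori estimates}\label{sec-apriori}

\subsection{Rescaling and moments}

As in \cite{Ku}, we pass to $w(\tau)=\sqrt\nu\,\omega(\tau/\nu)$. It solves
\begin{equation}\label{eqn-w}
\ud w+\bigl[R\,B(w,w)+A^pw\bigr]\ud\tau=\sum_jb_je_j\,\ud\bigl(\sqrt\nu\,L_j(\tau/\nu)\bigr),\qquad R=\nu^{-3/2}.
\end{equation}
From now on $\mu$ is the law of $\sqrt\nu\,\omega$ under $\mu_\nu$, so that $\Pi_\nu(K)=\int|(I-P_K)w|_p^2\,\ud\mu$. We write $\E_{w_0}$ and $\PP_{w_0}$ for the solution of \eqref{eqn-w} started at $w_0$, and $\cG$ for its generator. If $L_j$ is as in Assumption \ref{P1}, then by the Taylor formula its contribution to $\cG F(w)$ is
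\begin{equation}\label{eqn-J}
\frac{b_j^2}{2}\int_\R\frac{\partial^2F}{\partial w_j^2}\bigl(w+\sqrt\nu\,b_jze_j\bigr)\,\pi_j(\ud z),
\end{equation}
where $\pi_j$ is a probability measure with finite second moment which depends only on the law of $L_j$. By \eqref{eqn-B}, the term $B$ does not contribute to $\cG F$ when $F$ is a function of $|w|^2$ and $|w|_{-1}^2$.

\begin{lemma}\label{lem-moments}
Under either of Assumptions \ref{P1} and \ref{P2}, an invariant measure exists, and
\begin{equation}\label{eqn-mom1}
\E_{w_0}\int_0^2|w^\circ|_p^2\,\ud\tau\le C\bigl(1+\cE(w_0)\bigr),\qquad \int(1+|w^\circ|^2)|w^\circ|_p^2\,\ud\mu\le C .
\end{equation}
Under Assumption \ref{P1} we also have
\begin{equation}\label{eqn-mom2}
\sup_{\tau\ge0}\E_{w_0}|w(\tau)|^4\le C(1+|w_0|^4),\qquad \int\bigl(|w|^4+|w|_p^2\bigr)\,\ud\mu\le C .
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app}. There we also justify the identity $\int\cG F\,\ud\mu=0$ for the functions $F$ used below.

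\subsection{The flow visits a neighbourhood of the shear}

\begin{proposition}\label{prop-reach}
Let Assumptions \ref{P1} and \ref{F2} hold. For all $\varepsilon>0$ and $a_*\ge1$ there exist $a^*,c_0>0$ such that, for all small $\nu$,
\[
\mu\bigl(a_*\le|a|\le a^*,\ \cE\le\varepsilon a^2\bigr)\ge c_0 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} Put $\gamma=1/(\lambda_2-1)$ and
\[
X=|w|_{-1}^2-\gamma\cE=\sum_jx_jw_j^2,\qquad x_j=\gamma\Bigl(\frac{\lambda_2}{\lambda_j}-1\Bigr).
\]
We have $x_1=1$ and $x_j\le0$ for $j\ge2$, so that $a^2-\gamma\cE\le X\le a^2$. By Assumption \ref{F2}, the number $r_0=\frac18\sum_jx_jb_j^2$ is positive. Moreover,
\begin{equation}\label{eqn-X}
\cG X=8r_0-2\sum_jx_j\lambda_j^pw_j^2\ge8r_0-2X .
\end{equation}
Hence $\int X\,\ud\mu\ge4r_0$. By \eqref{eqn-mom2} and the Cauchy--Schwarz inequality, $\mu(X\ge2r_0)\ge2c$. By the Chebyshev inequality there is $s_0$, independent of $\nu$, such that
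\begin{equation}\label{eqn-start}
\mu(X\ge2r_0,\ \cE\le s_0)\ge c .
\end{equation}

\textbf{Step 2.} In the rest of this proof constants may depend on $\varepsilon$ and $a_*$. Put $\Gamma=\gamma+2/\varepsilon$. Choose a smooth convex function $h$ with $h(s)=\gamma s$ for $s\le s_0$ and $h'(s)=\Gamma$ for $s\ge s_0+1$. Let
\[
Y=|w|_{-1}^2-h(\cE),\qquad r_1=\max\{a_*^2,\ \Gamma(s_0+1),\ 2r_0\}.
\]
Note that $Y\le X\le a^2$. If $Y>r_1$, then $a^2>r_1$ and
\[
\Gamma(\cE-s_0-1)\le h(\cE)\le|w|_{-1}^2\le a^2+\gamma\cE ,
\]
which gives $\cE\le\varepsilon a^2$. It is therefore enough to bound $\mu(Y>r_1)$ from below. The restriction $|a|\le a^*$ can then be added by \eqref{eqn-mom2}.

\textbf{Step 3.} Let $\varphi$ be a convex non-decreasing $C^3$ function whose first three derivatives are bounded and which satisfies $\varphi'(r)=(r-r_0)_+^3e^{nr}$ for $r\le r_1$. The number $n$ is chosen below. Then $\varphi''\ge n\varphi'$ on $(-\infty,r_1]$. Put $F=\varphi(Y)$.

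Since $h'\ge\gamma$, we have $h'(\cE)(\lambda_j-1)\ge1$ for $j\ge2$. Also $sh'(s)\ge h(s)$. So the drift of $Y$ due to $A^p$ is
\[
-2a^2+2\sum_{j\ge2}\lambda_j^{p-1}\bigl(h'(\cE)(\lambda_j-1)-1\bigr)w_j^2\ \ge\ -2|w|_{-1}^2+2h'(\cE)\cE\ \ge\ -2Y .
\]
Next, $h'$ is bounded and $h''$ has compact support, so $\partial^2Y/\partial w_j^2\ge-C$. On the support of $\varphi''(Y)$ we have $a^2\ge r_0$. Hence
\[
\frac{\partial^2F}{\partial w_1^2}\ge4r_0\varphi''(Y),\qquad \frac{\partial^2F}{\partial w_j^2}\ge-C\varphi'(Y)\quad(j\ge2).
\]
We insert this in \eqref{eqn-J}. Since $\varphi'$ and $\varphi''$ are Lipschitz and $|Y(w+ze_j)-Y(w)|\le C(|w||z|+z^2)$, we get
\[
\cG F\ge2b_1^2r_0\,\varphi''(Y)-(2Y+C_1)\varphi'(Y)-C_\varphi\sqrt\nu\,(1+|w|),
\]
where $C_1$ does not depend on $\varphi$. Choose $n$ such that $2b_1^2r_0n\ge2r_1+C_1+1$. Then the first two terms add up to at least $\varphi'(Y)$ when $Y\le r_1$, and to at least $-C(1+|w|^2)$ when $Y>r_1$. From $\int\cG F\,\ud\mu=0$ and \eqref{eqn-mom2} we infer that
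\[
\varphi'(2r_0)\,\mu(2r_0\le Y\le r_1)\le C\mu(Y>r_1)^{1/2}+C\sqrt\nu .
\]
By \eqref{eqn-start}, $\mu(Y\ge2r_0)\ge c$. Thus $\mu(Y>r_1)$ is bounded from below for small $\nu$.
\end{proof}

\section{Auxiliary quadratic forms}\label{sec-forms}

This section is deterministic. Throughout it, $v$ is non-zonal, $\phi=A^{-1}v$ and $\theta=\Lambda v=v-\phi$. By \eqref{eqn-Hardy},
\begin{equation}\label{eqn-weak}
|v|_{-1}\le C|\theta\sin y|,\qquad |v|^2\le C|\theta/\sin y|\,|\theta\sin y|\le C|v|_1|\theta\sin y| .
\end{equation}

\subsection{A form which is monotone along the linearised flow}

Let $\cD=\sin y\,\partial_y+\frac12\cos y$. For non-zonal $f,g$ define
\[
\Phi(f,g)=\ip{\partial_x^{-1}\Lambda f}{\cD\Lambda g}=:\ip f{\cM g}.
\]
The operators $\cD$ and $\partial_x^{-1}$ are antisymmetric and commute, so $\Phi$ is symmetric. For every $s\ge0$ we have $|\cM g|_s\le C|g|_{s+1}$.

\begin{lemma}\label{lem-Phi}
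There is $\delta_0>0$ such that, if $W=\sin y+Z$ is zonal and $|Z|_3\le\delta_0$, then
\[
\Phi(\cL_Wv,v)\ge\frac\beta4|\theta\sin y|^2\qquad\text{for all non-zonal }v\in H^1 .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $Z=0$. Then $\Phi(\cL_{e_1}v,v)=\ip{\Lambda(\theta\cos y)}{\cD\theta}$. Different Fourier modes in $x$ do not interact, so we may assume that $\theta$ is $\sqrt2\cos kx$ or $\sqrt2\sin kx$ times $\sum_{n\ge1}\theta_n\sin ny$. With $\theta_0=0$, the $n$-th coefficients of $\theta\cos y$ and $\cD\theta$ are
\[
\tfrac12(\theta_{n-1}+\theta_{n+1})\qquad\text{and}\qquad\tfrac12\bigl[(n-\tfrac12)\theta_{n-1}-(n+\tfrac12)\theta_{n+1}\bigr].
\]
Their product equals $\frac18(\theta_{n+1}-\theta_{n-1})^2+\frac14[(n-1)\theta_{n-1}^2-(n+1)\theta_{n+1}^2]$. The operator $\Lambda$ multiplies the $n$-th coefficient by $d_n=1-1/(k^2+n^2)$. Putting $d_0=0$ and summing by parts, we find
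\[
\Phi(\cL_{e_1}v,v)=\frac18\sum_{n\ge1}d_n(\theta_{n+1}-\theta_{n-1})^2+\frac14\sum_{n\ge1}n(d_{n+1}-d_{n-1})\theta_n^2 .
\]
The sequence $d_n$ is increasing and $d_1\ge\beta$. Since $|\theta\sin y|^2=\frac14\sum_{n\ge1}(\theta_{n+1}-\theta_{n-1})^2+\frac12\theta_1^2$, we obtain $\Phi(\cL_{e_1}v,v)\ge\frac\beta2|\theta\sin y|^2$.

\textbf{Step 2.} It remains to show that $|\Phi(\cL_Zv,v)|\le C|Z|_3|\theta\sin y|^2$. Put $V=U_Z$, so that $V'=-Z$. Recall that $\|Z\|_{C^2}\le C|Z|_3$. We have
\[
\Phi(\cL_Zv,v)=\ip{V\theta+r}{\cD\theta},\qquad r=(V-Z')\phi-A^{-1}(Vv-Z'\phi).
\]
An integration by parts gives $\ip{V\theta}{\cD\theta}=\frac12\ip{Z\sin y}{\theta^2}$. As $Z$ vanishes on the walls, $|Z(y)|\le C|Z|_3\sin y$, and this term has the required bound. Further, $|r|_1\le C|Z|_3|v|_{-1}$. By \eqref{eqn-Hardy} and \eqref{eqn-weak},
\[
|\ip r{\cD\theta}|=|\ip{\cD r}{\theta}|\le\bigl(|\partial_yr|+|r/\sin y|\bigr)|\theta\sin y|\le C|Z|_3|\theta\sin y|^2 .\qedhere
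\]
\end{proof}

\subsection{A form which is conserved by the linearised flow}

For a smooth even $2\pi$-periodic function $m(y)$ put $Q_m(f,g)=\ip{mf-A^{-1}f}{g}$. Integrating by parts and using \eqref{eqn-B}, we get
\begin{equation}\label{eqn-Qid}
Q_m(\cL_Wv,v)=\ip{(U_W-mW')v}{\partial_x\phi},\qquad Q_m\bigl(B(v,v)^{\ne},v\bigr)=\tfrac12\ip{m'\partial_x\phi}{v^2}.
\end{equation}

\begin{lemma}\label{lem-Q}
Let $p\ge8$. There is $\delta_1>0$ with the following property. Let $W_0$ be zonal with $|W_0-\sin y|_p\le\delta_1$, let $N\ge1$ and put $\overline W=P_NW_0$. Then there is a form $Q=Q_m$ such that, for all non-zonal $v\in H^p$ and zonal $W\in H^2$,
\begin{enumerate}
\item $c|v|^2\le Q(v,v)\le C|v|^2$;
\item $|Q(\cL_Wv+B(v,v)^{\ne},v)|\le C\bigl(|W-\overline W|_2+|v|_1\bigr)|v|^2$;
\item $-CN^6|v|^2\le Q(A^pv,v)\le C|v|_p^2+CN^6|v|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\overline W=\sin y+\overline Z$. For small $\delta_1$, the function $\overline W'$ has exactly one zero $y_*$ in $[0,\pi]$. It is simple and close to $\pi/2$. Define
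\[
m=\frac{U_{\overline W}-U_{\overline W}(y_*)}{\overline W'}=1+\frac{g-g(y_*)}{\overline W'},\qquad g=U_{\overline Z}-\overline Z' .
\]
This function is smooth, even and periodic. Near $y_*$ we divide the numerator and the denominator by $y-y_*$, which costs one derivative. The Leibniz rule and interpolation then give $\|m-1\|_{C^i}\le C_i\|\overline Z\|_{C^{i+2}}$. Therefore
\[
\|m-1\|_{C^1}\le C\delta_1,\qquad \|m-1\|_{C^p}\le C|\overline Z|_{p+3}\le CN^3 .
\]
Assertion (i) follows from the first bound and $\Lambda\ge\beta$.

The function $U_{\overline W}-m\overline W'$ is constant and $\ip v{\partial_x\phi}=0$. So \eqref{eqn-Qid} shows that $Q(\cL_{\overline W}v,v)=0$. Applying \eqref{eqn-Qid} to $W-\overline W$ and using $|\partial_x\phi|_{L^\infty}\le C|v|_1$, we get (ii).

Finally, $|(m-1)v|_p\le C\delta_1|v|_p+CN^3|v|$, and
\[
Q(A^pv,v)=|v|_p^2-|v|_{p-1}^2+\ip{A^{p/2}v}{A^{p/2}((m-1)v)} .
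\]
Since $|v|_p^2-|v|_{p-1}^2\ge\beta|v|_p^2$, assertion (iii) follows from the Young inequality.
\end{proof}

\section{Dissipation near the shear}\label{sec-window}

In this section $p\ge8$, and Assumptions \ref{P1} and \ref{F1} hold. The following result is the main estimate of the paper. Its first part says that an $x$-dependent perturbation which is not very small causes strong dissipation. Its second part says that, when the perturbation is very small, the noise causes dissipation at high wavenumbers.

\begin{proposition}\label{prop-window}
There exist $\delta,c_1\in(0,1)$ such that the following holds for all small $\nu$. Let $w_0\in H^p$ have first coefficient $a$ and non-zonal part $v_0$, and assume that $|a|\ge1$ and $|w_0^\circ|_p\le\delta|a|$. Put
\[
\kappa=\frac{\nu^{3/2}}{|a|},\qquad \rho=\max\Bigl\{\frac{|v_0|}{|a|},\ \kappa^{2/5}\Bigr\},\qquad s(w_0)=\kappa\rho^{-1/2}\in[\kappa,1].
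\]
\begin{enumerate}
\item If $|v_0|>|a|\kappa^{2/5}$, then
\[
\E_{w_0}\int_0^{s(w_0)}|w^\circ|_p^2\,\ud\tau\ge c_1a^2s(w_0).
\]
\item If $|v_0|\le|a|\kappa^{2/5}$ and $K=\nu^{-1/(2p)}$, then
\[
\E_{w_0}\int_0^{s(w_0)}|(I-P_K)w|_p^2\,\ud\tau\ge\bigl(c_1-Ca^2\nu^{3/400}\bigr)s(w_0).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. Normalisation.} The map $w\mapsto-w(-x,y)$ preserves \eqref{eqn-w} up to the signs of the $b_j$, so we may assume $a>0$. We replace $w$ by $t\mapsto w(\kappa t)/a$ and keep the notation $w=W+v$ and $w_0=W_0+v_0$. By \eqref{eqn-split},
\begin{align}
\ud W+\bigl[B(v,v)^0+\kappa A^pW\bigr]\ud t&=\ud\zeta^0,\label{eqn-W}\\
\ud v+\bigl[\cL_Wv+B(v,v)^{\ne}+\kappa A^pv\bigr]\ud t&=\ud\zeta^{\ne},\label{eqn-v}
\end{align}
where $\zeta(t)=a^{-1}\sqrt\nu\sum_jb_je_jL_j(\kappa t/\nu)$. Now $|W_0-\sin y|_p\le\delta$ and $|v_0|\le\rho$. For small $\nu$ we have $\rho\le\delta$. Put
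\[
T=\rho^{-1/2},\qquad N=\rho^{-1/5},\qquad \rho_1=\rho^{4/5}.
\]
Since $\kappa\le\rho^{5/2}$, we have $\kappa T\le\rho^2$, with equality in case (ii). Since $\nu a^{-4}\le\kappa^{2/3}$,
\begin{equation}\label{eqn-zeta}
\E[\zeta]_T\le C\rho^2,\qquad \E[\zeta]_T^2\le C\bigl((\kappa T)^2+\kappa^{2/3}\kappa T\bigr)\le C\rho^{11/3}.
\end{equation}
Let $\Xi(t)=\int_0^te^{-\kappa(t-r)A^p}\ud\zeta^0(r)$. It takes values in a fixed finite-dimensional space, and the Doob inequality gives $\E\sup_{t\le T}|\Xi(t)|_3^2\le C\rho^2$. Define the stopping time
\[
\sigma=T\wedge\inf\Bigl\{t:\ |v(t)|\ge\rho_1\ \text{ or }\ |\Xi(t)|_3\ge\rho_1\ \text{ or }\ \int_0^t|v|_p^2\,\ud r\ge T\rho_1^2/\rho^2\Bigr\},
\]
and put
\[
S=\sup_{t\le\sigma}|v(t)|^2,\qquad \mathsf D=\E\int_0^\sigma|v|_p^2\,\ud t .
\]
Note that $\E S^2<\infty$, because $S\le2\rho_1^2+2[\zeta]_T$. Constants below do not depend on $\delta$, which we take as small as is needed. We use repeatedly that $|v|_i\le|v|^{1-i/8}|v|_p^{i/8}$ for $0\le i\le8$.

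\textbf{Step 2. The zonal part hardly moves.} For $i\in\{2,3\}$ the product inequality gives
\[
|B(v,v)|_i\le C\bigl(|v|_1|v|_{i+1}+|v|_2|v|_i\bigr)\le C|v|^{2-(i+2)/8}|v|_p^{(i+2)/8}.
\]
By the H\"older inequality and the definition of $\sigma$,
\begin{equation}\label{eqn-path}
\int_0^\sigma|B(v,v)|_i\,\ud t\le CT\rho_1^2\rho^{-(i+2)/8},\qquad \int_0^\sigma|v|_1\,\ud t\le T\rho_1\rho^{-1/8}=\rho^{7/40}.
\end{equation}
The first bound is $C\rho^{3/5}$ for $i=2$ and $C\rho^{19/40}$ for $i=3$. For $t\le T$ we also have
\[
|(e^{-\kappa tA^p}-I)W_0|_i\le(\kappa T)^{(p-i)/(2p)}|W_0|_p\le C\rho^{1-i/8}.
\]
Put $\overline W=P_NW_0$, so that $|W_0-\overline W|_2\le N^{-6}$. The Duhamel formula for \eqref{eqn-W} now shows that, for $t<\sigma$,
\begin{equation}\label{eqn-Wclose}
|W(t)-\overline W|_2\le C\rho^{3/5},\qquad |W(t)-\sin y|_3\le\delta+C\rho^{19/40}\le\delta_0 .
\end{equation}

\textbf{Step 3. The non-zonal part does not grow.} Let $Q$ be the form from Lemma \ref{lem-Q}, and write $Q(v)=Q(v,v)$. The It\^o formula for \eqref{eqn-v} gives
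\begin{equation}\label{eqn-Ito}
Q(v(t))+2\kappa\int_0^tQ(A^pv,v)\,\ud r=Q(v_0)+I(t)+M(t)+\mathscr R(t).
\end{equation}
The three processes on the right-hand side have the following properties.
\begin{itemize}
\item $I$ is the quadratic variation of $\zeta^{\ne}$ in the norm $Q^{1/2}$. It is non-decreasing, $I\le C[\zeta]$, and its compensator is $\kappa qt$, where $q=a^{-2}\sum^{\ne}b_j^2Q(e_j)\ge ca^{-2}$.
\item $M(t)=2\int_0^tQ(v(r-),\ud\zeta^{\ne}(r))$ is a martingale. Its predictable quadratic variation at time $\sigma$ is at most $C\kappa TS\le C\rho^2S$.
\item $\mathscr R(t)=-2\int_0^tQ(\cL_Wv+B(v,v)^{\ne},v)\,\ud r$. By Lemma \ref{lem-Q}(ii), \eqref{eqn-path} and \eqref{eqn-Wclose}, its total variation on $[0,\sigma]$ is at most $C(T\rho^{3/5}+\rho^{7/40})S\le C\rho^{1/10}S$.
\end{itemize}
Note also that $\kappa TN^6\le\rho^{4/5}$. By parts (i) and (iii) of Lemma \ref{lem-Q}, and since $\rho$ is small,
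\[
S\le C\Bigl(\rho^2+[\zeta]_T+\sup_{t\le\sigma}|M(t)|\Bigr).
\]
The Doob inequality gives $\E\sup_{t\le\sigma}M(t)^2\le C\rho^2\,\E S$. Together with \eqref{eqn-zeta}, this yields
\begin{equation}\label{eqn-S}
\E S\le C\rho^2,\qquad \E S^2\le C\rho^{11/3}.
\end{equation}

In Steps 4 and 5 we assume that $\mathsf D\le T$. Then the Chebyshev and H\"older inequalities give
\begin{equation}\label{eqn-exit}
\PP(\sigma<T)\le C\rho^2/\rho_1^2=C\rho^{2/5},\qquad \E\int_0^\sigma|v|_1^2\,\ud t\le CT\rho^{7/4}.
\end{equation}

\textbf{Step 4. The non-zonal part is usually much smaller than $\rho$.} We apply the It\^o formula to $\Phi(P_Nv,P_Nv)$ on $[0,\sigma]$ and take expectations. We have
\[
|\Phi(P_Nf,P_Ng)|\le CN|f||g|,\qquad |\Phi(P_NA^pv,P_Nv)|\le CN|v|_p^2 .
\]
So the boundary terms, the It\^o correction and the viscous term contribute at most
\[
CN(\E S+\kappa T+\kappa\mathsf D)\le CN\rho^2=CT\rho^{92/40}.
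\]
For the non-linear term, \eqref{eqn-B} shows that, for $t<\sigma$,
\[
|\Phi(P_NB(v,v)^{\ne},P_Nv)|\le C|v|_1^3\le C\rho_1|v|^{13/8}|v|_p^{3/8}.
\]
By the H\"older inequality its contribution is at most $CT\rho_1\rho^{13/8}=CT\rho^{97/40}$.

For the linear term we use $|\cL_Wv|\le C|v|_1$ and $|P_N\cM P_Nv-\cM v|\le CN^{-7}|v|_8$. By Lemma \ref{lem-Phi}, which applies because of \eqref{eqn-Wclose},
\[
\Phi(P_N\cL_Wv,P_Nv)\ge\frac\beta4|\theta\sin y|^2-CN^{-7}|v|_1|v|_p .
\]
By \eqref{eqn-exit}, the last term contributes at most $CTN^{-7}\rho^{7/8}=CT\rho^{91/40}$. Altogether,
\[
\E\int_0^\sigma|\theta\sin y|^2\,\ud t\le CT\rho^{91/40}.
\]
From \eqref{eqn-weak}, \eqref{eqn-exit} and the Cauchy--Schwarz inequality we infer that
\begin{equation}\label{eqn-gain}
\E\int_0^\sigma|v|^2\,\ud t\le CT\rho^{2+1/80}.
\end{equation}

\textbf{Step 5. What is not stored has been dissipated.} We integrate $1-t/T$ over $[0,\sigma]$ against the differential of \eqref{eqn-Ito} and take expectations. Using Lemma \ref{lem-Q}(iii) and \eqref{eqn-S}, we get
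\[
Q(v_0)+\frac{\kappa qT}{2}\,\PP(\sigma=T)\le\E\bigl[Q(v(\sigma))\mathbf 1_{\{\sigma<T\}}\bigr]+\frac1T\E\int_0^\sigma Q(v)\,\ud t+C\kappa\mathsf D+C\rho^{2+1/10}.
\]
By \eqref{eqn-S} and \eqref{eqn-exit}, the first term on the right is at most $C\rho^{11/6+1/5}=C\rho^{2+1/30}$. The second is bounded in \eqref{eqn-gain}. Since $\PP(\sigma=T)\ge1/2$, we have proved that
\begin{equation}\label{eqn-alt}
\text{either}\quad\mathsf D>T\qquad\text{or}\qquad\kappa\mathsf D\ge c|v_0|^2+ca^{-2}\kappa T-C\rho^{2+1/80}.
\end{equation}

\textbf{Step 6. Conclusion.} In case (i) we have $|v_0|=\rho\le\delta$ and $\rho^2\ge\kappa T$. For small $\delta$, \eqref{eqn-alt} gives $\mathsf D\ge cT$.

In case (ii) we have $\rho^2=\kappa T$ and $\rho\le\nu^{3/5}$. So \eqref{eqn-alt} gives $\mathsf D\ge(ca^{-2}-C\nu^{3/400})T$. On the other hand, by \eqref{eqn-S},
\[
\E\int_0^\sigma|P_Kv|_p^2\,\ud t\le K^{2p}\,T\,\E S\le C\nu^{1/5}T .
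\]
We subtract this from the lower bound for $\mathsf D$. Returning to the variables of \eqref{eqn-w} multiplies the integrals by $a^2\kappa$, and $\kappa T=s(w_0)$. Both assertions follow.
\end{proof}

\section{Existence of the cascade}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\delta$ and $c_1$ be as in Proposition \ref{prop-window}. For $1\le a_1\le a_2$ put
\[
G(a_1,a_2)=\{w\in H^p:\ a_1\le|a|\le a_2,\ |w^\circ|_p\le\delta|a|\}.
\]
We split this set into $G^{\rm i}(a_1,a_2)$ and $G^{\rm ii}(a_1,a_2)$, according to which case of Proposition \ref{prop-window} applies. The main task is to show that a set of the second kind has $\mu$-measure bounded from below.

Let $\varepsilon\le1/(2\gamma)$ and $a_*\ge1$ be constants to be chosen, where $\gamma=1/(\lambda_2-1)$ as before. In Steps 1 and 2 we fix $w_0$ with first coefficient $a_0$ such that $|a_0|\ge a_*$ and $\cE(w_0)\le\varepsilon a_0^2$. By \eqref{eqn-mom1},
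\begin{equation}\label{eqn-budget}
\E_{w_0}\int_0^2|w^\circ|_p^2\,\ud\tau\le C\varepsilon'a_0^2,\qquad \varepsilon':=\varepsilon+a_*^{-2}.
\end{equation}

\textbf{Step 1.} By \eqref{eqn-X}, for $\tau\le1$,
\[
\E_{w_0}a(\tau)^2\ge\E_{w_0}X(w(\tau))\ge e^{-2}X(w_0)\ge e^{-2}a_0^2/2 .
\]
By \eqref{eqn-mom2}, $\E_{w_0}a(\tau)^4\le Ca_0^4$. The Paley--Zygmund and Chebyshev inequalities provide $c_2\in(0,1)$, independent of $\varepsilon$ and $a_*$, such that
\[
\PP_{w_0}\bigl(a_1\le|a(\tau)|\le a_2\bigr)\ge c_2,\qquad a_1=c_2|a_0|,\quad a_2=|a_0|/c_2 .
\]
We require $a_*\ge1/c_2$. From \eqref{eqn-budget} and the Chebyshev inequality,
\begin{equation}\label{eqn-G}
\int_0^1\PP_{w_0}\bigl(w(\tau)\in G(a_1,a_2)\bigr)\,\ud\tau\ge c_2-\frac{C\varepsilon'}{\delta^2c_2^2}.
\end{equation}

\textbf{Step 2.} We show that little of this time is spent in $G^{\rm i}=G^{\rm i}(a_1,a_2)$. Put $\Delta=\nu^{3/2}/a_2$, so that $\Delta\le s(w)\le1$ on $G^{\rm i}$. Fix $r\in[0,\Delta)$ and consider the grid $\{r+n\Delta:n\ge0\}\cap[0,1]$. Let $\tau_1$ be the first grid point at which $w\in G^{\rm i}$. Given $\tau_i$, put $s_i=s(w(\tau_i))$ and let $\tau_{i+1}$ be the first grid point not less than $\tau_i+s_i$ at which $w\in G^{\rm i}$. We stop when there is no such point.

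The intervals $[\tau_i,\tau_i+s_i)$ are disjoint and lie in $[0,2]$. They cover all the grid points at which $w\in G^{\rm i}$, and the $i$-th one contains at most $2s_i/\Delta$ grid points. By the Markov property and Proposition \ref{prop-window}(i),
\[
\Delta\sum_{r+n\Delta\le1}\PP_{w_0}\bigl(w(r+n\Delta)\in G^{\rm i}\bigr)\le2\,\E_{w_0}\sum_is_i\le\frac{2}{c_1a_1^2}\,\E_{w_0}\int_0^2|w^\circ|_p^2\,\ud\tau .
\]
Averaging over $r$ and using \eqref{eqn-budget}, we get
\[
\int_0^1\PP_{w_0}\bigl(w(\tau)\in G^{\rm i}\bigr)\,\ud\tau\le\frac{C\varepsilon'}{c_1c_2^2}.
\]
We now fix $\varepsilon$ so small and $a_*$ so large that, together with \eqref{eqn-G}, this implies
\begin{equation}\label{eqn-Gii}
\int_0^1\PP_{w_0}\bigl(w(\tau)\in G^{\rm ii}(a_1,a_2)\bigr)\,\ud\tau\ge c_2/2 .
\end{equation}

\textbf{Step 3.} Let $a^*$ and $c_0$ be given by Proposition \ref{prop-reach}. Put $\bar a=a^*/c_2$ and $G_*=G^{\rm ii}(1,\bar a)$. We integrate \eqref{eqn-Gii} with respect to $\mu$ over the set appearing in that proposition. Since $\mu$ is invariant, for all small $\nu$,
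\begin{equation}\label{eqn-mass}
\mu(G_*)\ge c_0c_2/2 .
\end{equation}
For $w\in G_*$ we have $s(w)=\kappa^{4/5}\in[\bar a^{-4/5}\nu^{6/5},\nu^{6/5}]$. Let $K=\nu^{-1/(2p)}$ and let $\nu$ be so small that $C\bar a^2\nu^{3/400}\le c_1/2$. By invariance and Proposition \ref{prop-window}(ii),
\[
\nu^{6/5}\,\Pi_\nu(K)=\int\E_{w_0}\int_0^{\nu^{6/5}}|(I-P_K)w|_p^2\,\ud\tau\,\mu(\ud w_0)\ge\mu(G_*)\,\frac{c_1}{2}\,\bar a^{-4/5}\nu^{6/5}.
\]
Since $\Pi_\nu$ is a non-increasing function of $K$, the theorem holds with $c_*=c_0c_1c_2\bar a^{-4/5}/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-limit}]
Tightness follows from \eqref{eqn-mom2}. For every fixed $K\ge\sqrt{\lambda_J}$ and all small $\nu$, we have $\int|P_Kw|_p^2\,\ud\mu=\eta-\Pi_\nu(K)\le\eta-c_*$. We pass to the limit in $\nu$ by lower semicontinuity and then let $K\to\infty$.

On $G_*$ we have $|a|\ge1$ and $|v|\le\bar a\nu^{3/5}$. By \eqref{eqn-mass}, for every $\varepsilon>0$ the closed set $\{|a|\ge1,\ |v|\le\varepsilon\}$ has $\mu_0$-measure at least $c_0c_2/2$. It remains to let $\varepsilon\to0$.
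\end{proof}

\section{The usual viscosity}\label{sec-stable}

When $p=1$ we control only one derivative of $w^\circ$. Under Assumption \ref{P2} this is compensated by the size of the shear.

\begin{proof}[Proof of Theorem \ref{thm-stable}]
We work with the stationary solution of \eqref{eqn-w}. Put $\fa=\nu^{1/2-1/\alpha}$ and $\xi=a/\fa$. Since $\alpha<2/25$,
\begin{equation}\label{eqn-fa}
R\,\fa^{-1/8}\to0\qquad\text{as }\nu\to0 .
\end{equation}

\textbf{Step 1.} By self-similarity, there is a copy $\tilde L$ of $L_1$ such that
\[
\ud\xi=-\bigl[\xi+R\fa^{-1}\ip{B(v,v)}{e_1}\bigr]\ud\tau+b_1\,\ud\tilde L .
\]
So $\xi(1)$ is the sum of three terms. The first is $e^{-1}\xi(0)$. The second is a stable random variable, which is independent of $\xi(0)$ and has a fixed bounded density. The third tends to $0$ in $L^1$, by \eqref{eqn-split} and \eqref{eqn-mom1}. Hence
\begin{equation}\label{eqn-anti}
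\limsup_{\nu\to0}\mu(|\xi|\le\varepsilon)\le C\varepsilon,\qquad\varepsilon>0 .
\end{equation}
If $g\in C_b^2(\R)$ and $\xi g'(\xi)$ is bounded, then $|\cG g(\xi)|\le C_g(1+R\fa^{-1}|v|^2)$. Since the $L_j$ are independent, $\cG$ obeys the Leibniz rule on the product of $g(\xi)$ and a function of $v$.

\textbf{Step 2.} Let $N=\fa^{1/2}$, $g(\xi)=\xi/(1+\xi^2)$ and $F=g(\xi)\Phi(P_Nv,P_Nv)$. We have
\[
B(w,w)^{\ne}=a\cL_{e_1}v+B(w^\circ,w^\circ)^{\ne}.
\]
By \eqref{eqn-B} and Step 1,
\[
\bigl|\cG F+2R\fa\,\xi g(\xi)\,\Phi(P_N\cL_{e_1}v,P_Nv)\bigr|\le CNR\,(1+|w^\circ|^2)(1+|w^\circ|_1^2).
\]
The operators $\cos y$ and $\cD$ change the index $n$ of a mode by one. Therefore, with $\theta=\Lambda v$,
\[
\bigl|\Phi\bigl([P_N,\cL_{e_1}]v,P_Nv\bigr)\bigr|=\bigl|\ip{\Lambda[P_N,\cos y]\theta}{\cD P_N\theta}\bigr|\le CN|(I-P_{N-2})v|^2\le CN^{-1}|v|_1^2 .
\]
Lemma \ref{lem-Phi}, applied to $P_Nv$ with $Z=0$, now gives
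\[
\Phi(P_N\cL_{e_1}v,P_Nv)\ge c|\theta\sin y|^2-CN^{-1}|v|_1^2 .
\]
From $\int\cG F\,\ud\mu=0$ and \eqref{eqn-mom1} we obtain
\[
\int\frac{\xi^2}{1+\xi^2}|\theta\sin y|^2\,\ud\mu\le C(N^{-1}+N\fa^{-1})\le C\fa^{-1/2}.
\]
By \eqref{eqn-weak} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn-vsmall}
\int_{\{|\xi|\ge\varepsilon\}}|v|^2\,\ud\mu\le C_\varepsilon\fa^{-1/4}.
\end{equation}
Since $\int|v|^4\,\ud\mu\le C$, \eqref{eqn-anti} and \eqref{eqn-vsmall} imply that $\int|v|^2\,\ud\mu\to0$.

\textbf{Step 3.} Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ for $|\xi|\le\varepsilon$ and to $1$ for $|\xi|\ge2\varepsilon$. Let $Q$ be the form $Q_m$ with $m=1$, and put $Z=W-ae_1$. By \eqref{eqn-Qid}, $Q(\cL_{e_1}v,v)=0$ and $Q(B(v,v)^{\ne},v)=0$. Applying $\int\cG F\,\ud\mu=0$ to $F=\chi(\xi)Q(v,v)$, we find
\[
2\int\chi\,Q(Av,v)\,\ud\mu=q_0\int\chi\,\ud\mu-2R\int\chi\,Q(\cL_Zv,v)\,\ud\mu+\int Q(v,v)\,\cG\chi\,\ud\mu .
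\]
The last integral tends to $0$ by Steps 1 and 2. Next, $\partial_xA^{-1}v$ is bounded in $L^\infty_yL^2_x$ by $C|v|$. So \eqref{eqn-Qid} gives $|Q(\cL_Zv,v)|\le C|Z|_1|v|^2$. By \eqref{eqn-mom1}, \eqref{eqn-vsmall} and \eqref{eqn-fa},
\[
R\int\chi\,|Q(\cL_Zv,v)|\,\ud\mu\le CR\Bigl(\int|Z|_1^2|v|^2\,\ud\mu\Bigr)^{1/2}\Bigl(\int\chi|v|^2\,\ud\mu\Bigr)^{1/2}\le C_\varepsilon R\,\fa^{-1/8}\to0 .
\]
Since $Q(Av,v)\le|v|_1^2$, \eqref{eqn-anti} shows that
\[
\liminf_{\nu\to0}\int\chi|v|_1^2\,\ud\mu\ge\frac{q_0}{2}(1-C\varepsilon).
\]
Finally, for $K=\nu^{-1/2}$ we have $\int\chi|P_Kv|_1^2\,\ud\mu\le C_\varepsilon\nu^{-1}\fa^{-1/4}\to0$. Subtracting this and letting $\varepsilon\to0$ completes the proof.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem-moments}}\label{app}

The functional $\cE$ is conserved by $B$ and does not depend on $a$, so the process $L_1$ does not enter its It\^o formula. From \eqref{eqn-J} and $\cE\le|w^\circ|_p^2$ we get
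\[
\cG\cE\le C-2\beta|w^\circ|_p^2,\qquad \cG\cE^2\le C(1+\cE)-4\beta\cE|w^\circ|_p^2\le C-\beta\cE^2-\beta\cE|w^\circ|_p^2 .
\]
After the usual localisation, the first inequality gives $\E_{w_0}\int_0^\tau|w^\circ|_p^2\,\ud r\le C(\cE(w_0)+\tau)$. The second gives $\E_{w_0}\cE(w(\tau))^2\le e^{-\beta\tau}\cE(w_0)^2+C$.

If $\mu$ is invariant, then
\[
\int(\cE^2\wedge n)\,\ud\mu\le\int\bigl((e^{-\beta\tau}\cE^2+C)\wedge n\bigr)\,\ud\mu .
\]
Letting $\tau\to\infty$ and then $n\to\infty$ shows that $\int\cE^2\,\ud\mu\le C$. Integrating the two inequalities for $\cG$ over a unit time interval along the stationary solution, we obtain the second bound in \eqref{eqn-mom1}. Under Assumption \ref{P1}, the same argument with $|w|^2$ in place of $\cE$ proves \eqref{eqn-mom2}.

To prove existence, fix $\nu$ and start from $w_0=0$. The time averages of the laws of $w^\circ$ are tight on $H$, because $H^p$ is compactly embedded in $H$. The coefficient $a$ is the sum of an Ornstein--Uhlenbeck process driven by $L_1$, whose laws are tight, and of a term bounded by $CR\int_0^\tau e^{-(\tau-r)}|v|^2\,\ud r$, whose mean is bounded in time. The Krylov--Bogoliubov theorem now applies.

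Finally, by the Burkholder--Davis--Gundy inequality the stationary solution satisfies $\E\sup_{\tau\le1}|w^\circ|^2<\infty$, and also $\E\sup_{\tau\le1}|w|^2<\infty$ under Assumption \ref{P1}. Each function $F$ to which we applied the identity $\int\cG F\,\ud\mu=0$ is bounded by a multiple of $1+|w^\circ|^2$, or of $1+|w|^2$ under Assumption \ref{P1}. In each case $\cG F$ is $\mu$-integrable. Hence the local martingale in the It\^o formula for $F$ has an integrable supremum, and the identity follows by taking expectations. \qed

\end{document}
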